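# How interacting soliton trains die in attractive Bose-Einstein condensates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many-body simulations indicate that bright soliton trains fragment, and that their humps drift apart even where mean-field theory predicts a collision. We solve this problem for large boson number N, starting from the Schrödinger equation. For any number of humps and any spacing 1 ≪ d ≪ √N, we prove that all reduced density matrices converge to those of a random soliton train, whose positions and phases obey the complex Toda chain with explicit Gaussian initial data. There is a sharp crossover at d = ln N. Well below it the train stays condensed while the forces act. At the crossover the collision is avoided with probability one, the train breaks up for every choice of phases, and infinitely many orbitals become macroscopically occupied.

---

Attractive atoms in a waveguide bind into bright solitons, which experiments often produce in trains [1]. In Gross-Pitaevskii (GP) theory, neighboring humps attract or repel according to their relative phase [2,3]. Adiabatic perturbation theory reduces a whole train to the complex Toda chain [4], and the force law has been proved for in-phase and opposite-phase pairs [5].

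Streltsov, Alon and Cederbaum found numerically that the many-body dynamics is very different [6]. In their simulations a train of K humps becomes K-fold fragmented. Two in-phase humps approach, miss the GP collision, and recede.

Effective repulsion was also seen in truncated-Wigner simulations [7]. Sreedharan *et al.* [8] traced the fragmentation to phase diffusion [9], obtained a time scale √N from a two-mode model of distant humps, and treated collisions numerically. Cosme *et al.* [10] showed that few-orbital expansions can misrepresent the spreading of the center of mass. Fluctuations of soliton parameters have been computed in linearized theory [11].

Rigorous work derives the focusing GP equation at fixed times [12]. Long times have been reached for dispersing [13] and for homogeneous [14] condensates. We know of no controlled many-body treatment of a train on the time scale on which it dies. Here we give one, with the forces and the quantum noise acting together.

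We consider N bosons on the line with

$$H=-\frac12\sum_i\partial_i^2-h\sum_{i<k}\delta(x_i-x_k),\qquad h=\frac{2K}{N},\tag{1}$$

where $K\ge2$ is fixed. In these units a hump of $N/K$ atoms has unit width. For a spacing $d$ we define $\epsilon^2=h+e^{-d}$ and take the limit

$$N\to\infty,\qquad d\to\infty,\qquad \frac d{\sqrt N}\to0,\qquad \frac h{\epsilon^2}\to\sigma^2 .\tag{2}$$

The number $\sigma^2$ measures the noise, and $g=1-\sigma^2$ measures the forces.

The initial state is the condensate $\phi^{\otimes N}$ with

$$\phi(x)\propto\sum_{j=1}^K\gamma_j\,{\rm sech}[\gamma_j(x-X_j)]\,e^{i\theta_j^0+i\epsilon p_j^0(x-X_j)} .\tag{3}$$

Here $X_j=jd+q_j^0$ and $\gamma_j=1+\epsilon\nu_j^0$. The real parameters $q^0,\theta^0,p^0,\nu^0$ are fixed and arbitrary, with $\sum_j\nu_j^0=0$.

The limiting dynamics, in the slow time $\tau=\epsilon t$, is the complex Toda chain for $z_j=q_j-i\theta_j$:

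$$\ddot z_j=f_j\equiv4g\,(E_j-E_{j-1}),\qquad E_j=e^{z_j-z_{j+1}},\qquad E_0=E_K=0 .\tag{4}$$

We write $\dot z_j=p_j-i\nu_j$. At $\tau=0$ we set $q=q^0$ and $\theta=\theta^0$. The initial $p$ and $\nu$ are independent Gaussian vectors with means $p^0,\nu^0$ and

$${\rm Cov}(p_j,p_l)=\frac{\sigma^2}6\delta_{jl},\qquad{\rm Cov}(\nu_j,\nu_l)=\frac{\sigma^2}2\Big(\delta_{jl}-\frac1K\Big).\tag{5}$$

Each trajectory defines an orbital

$$\phi_\tau(x)=\frac1{\sqrt{2K}}\sum_je^{i\theta_j(\tau)}\,{\rm sech}\big(x-jd-q_j(\tau)\big).$$

**Theorem.** *Let $\rho^{(k)}(t)$ be the exact k-body density matrix, normalized to unit trace. If $\sigma>0$, the solution of (4) exists for all $\tau\ge0$ with probability one, and for every k and every $\tau_0<\infty$,*

$$\sup_{0\le\tau\le\tau_0}{\rm Tr}\,\Big|\rho^{(k)}(\tau/\epsilon)-\mathbb E\,|\phi_\tau\rangle\langle\phi_\tau|^{\otimes k}\Big|\longrightarrow0\tag{6}$$

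*in the limit (2). If $\sigma=0$ the trajectory is deterministic, and (6) holds for every $\tau_0$ below its blow-up time.*

The Supplemental Material proves the theorem and the statements about general K below.

**Forces.** We begin with two equal humps at rest and $q^0=0$. The difference $Z=z_2-z_1$ obeys $\ddot Z=-8ge^{-Z}$. Thus $\Omega^2=\dot Z^2-16ge^{-Z}$ is conserved, and $y=e^{Z/2}$ solves $\ddot y=\Omega^2y/4$. The separation is therefore

$$d+2\ln\Big|\cosh\frac{\Omega\tau}2+\frac w\Omega\sinh\frac{\Omega\tau}2\Big|,\qquad\Omega^2=w^2\mp16g .\tag{7}$$

The upper sign is for relative phase 0 and the lower sign for π. The real and imaginary parts of $w=\dot Z(0)$ are independent centered Gaussians with variances $\sigma^2/3$ and $\sigma^2$.

Without noise, the in-phase pair collides at $t=\frac\pi4e^{d/2}$. With noise, the logarithm almost surely stays finite, and the humps leave with relative speed $\epsilon|{\rm Re}\,\Omega|>0$. This accounts for the avoided collision of Ref. [6].

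No new repulsive force is involved. We have $2({\rm Re}\,\Omega)^2=|w^2\mp16g|+{\rm Re}\,w^2\mp16g$. For $0<\sigma<1$ the triangle inequality then gives, almost surely, $|{\rm Re}\,\Omega|<|{\rm Re}\,w|$ for phase 0 and the opposite inequality for phase π. In-phase humps are unbound by the noise, yet they still leave more slowly than they would without forces.

The break-up is general. For $0<\sigma<1$, any K and any phases, with probability one

$$q_j(\tau)=v_j\tau+{\rm const}+o(1)\quad(\tau\to\infty),\qquad v_1<v_2<\dots<v_K .\tag{8}$$

**Fragmentation.** The theorem separates three regimes.

- If $Ne^{-d}\to\infty$, then $\sigma=0$. The gas stays fully condensed on the time scale $e^{d/2}$, up to the first collision.
- If $d=\ln N+O(1)$, forces and noise compete. The limit is the image of a Gaussian under the nonlinear flow (4).
- If $Ne^{-d}\to0$, then $g=0$. Positions and phases spread freely.

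In the last two regimes, infinitely many natural orbitals are macroscopically occupied at every $\tau>0$. The largest fraction obeys

$$\lim_{N\to\infty}n_1(\tau/\epsilon)\le\frac{\sqrt{3\pi^3K}}{2\sigma\tau}.\tag{9}$$

Fragmentation therefore does not stop at K orbitals, in line with the indications of Refs. [8,10]. The lifetime, defined as in Ref. [6] by $n_1=1-1/e$, lies between two positive multiples of $\sqrt N$.

**Detection.** Since (6) holds for all k, a single image shows K undeformed solitons at random positions. The averaged momentum distribution is, up to an error vanishing in $L^1$,

$$\frac\pi{4K}\,{\rm sech}^2\frac{\pi k}2\;\mathbb E\Big|\sum_je^{i\theta_j-ik(jd+q_j)}\Big|^2 ,$$

where k now denotes momentum.

The parameters of Ref. [6], $N=2000$ and $d=8$, give $\sigma^2\approx0.86$ and $g\approx0.14$, so they lie in the crossover. The noiseless collision time from (7) is 42.9, against about 42 in their GP calculation. For their ⁷Li setup, $1/\epsilon$ corresponds to 0.29 s. These figures are only indicative, because we prove no rate of convergence. The long-time statements take $N\to\infty$ before $\tau\to\infty$.

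**References**

[1] K. E. Strecker *et al.*, Nature **417**, 150 (2002).
[2] V. I. Karpman and V. V. Solov'ev, Physica D **3**, 487 (1981).
[3] J. P. Gordon, Opt. Lett. **8**, 596 (1983).
[4] V. S. Gerdjikov, D. J. Kaup, I. M. Uzunov, and E. G. Evstatiev, Phys. Rev. Lett. **77**, 3943 (1996).
[5] J. Holmer and Q. Lin, arXiv:1108.4859.
[6] A. I. Streltsov, O. E. Alon, and L. S. Cederbaum, arXiv:1012.0334.
[7] B. J. Dąbrowska-Wüster, S. Wüster, and M. J. Davis, arXiv:0812.0493.
[8] A. Sreedharan *et al.*, arXiv:1904.11878 and arXiv:1904.06552.
[9] Y. Lai and H. A. Haus, Phys. Rev. A **40**, 844 and 854 (1989).
[10] J. G. Cosme, C. Weiss, and J. Brand, arXiv:1510.07845.
[11] O. V. Marchukov *et al.*, Phys. Rev. Lett. **125**, 050405 (2020); J. Ruhl, V. Dunjko, and M. Olshanii, arXiv:2506.21709.
[12] X. Chen and J. Holmer, arXiv:1308.3895.
[13] P. T. Nam, S. Rademacher, and A. Soffer, arXiv:2511.12748.
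[14] N. Benedikter, C. Boccato, and U. Morellini, arXiv:2611.23493.

---

# Supplemental Material

We first show that the energy controls the shape of the train at all times. We then derive a Liouville equation for the collective coordinates and solve it.

Three ideas are borrowed. The sum of squares below extends the factorization associated with McGuire's bound state [S1]. Localized conservation laws with wide cutoffs come from classical multi-soliton theory [S2]. Identifying a mean-field limit through a Liouville equation follows Ref. [S3].

## Energy of a train

We work in Fock space with the rescaled field $u=\sqrt h\,\hat\Psi$. For n bosons $(u(x)\Psi)(y)=\sqrt{hn}\,\Psi(x,y)$, and $[u(x),u^\dagger(z)]=h\delta(x-z)$. Hamiltonians are understood as quadratic forms on $H^1$. We use throughout that $h\le\epsilon^2$, $e^{-d}\le\epsilon^2$ and $\epsilon d\to0$.

Put $Q={\rm sech}$ and $\xi_j=jd$. Divide the line into cells $I_j=(b_{j-1},b_j)$, with $b_j=\xi_j+d/2$ for $0<j<K$, $b_0=-\infty$ and $b_K=\infty$. Define

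$$M(x)=h\,\#\{i:x_i<x\},\qquad m_j=M(b_j)-2j,$$

$$W(x)=M(x)+\tfrac h2-(2j-1)\quad(x\in I_j),\qquad r(x)=u'(x)+W(x)u(x).$$

With $W_i=W(x_i)$ and $A_i=\partial_i+W_i$, we have

$$\|r\Psi\|^2\equiv\int\|r(x)\Psi\|^2dx=h\sum_i\|A_i\Psi\|^2 .$$

The $W_i$ in cell j are the midpoints of consecutive intervals of length h that fill $[-1+m_{j-1},1+m_j]$. Hence

$$2h\sum_{x_i\in I_j}W_i=(1+m_j)^2-(1-m_{j-1})^2,\qquad\frac h2\sum_iW_i^2=\sum_{j=1}^{K-1}m_j^2+he_n,\tag{S1}$$

where $he_n=\frac K3+\frac12(m_K+m_K^2+\frac13m_K^3)-\frac{h^3n}{24}$ and $m_K=h(n-N)$. Furthermore,

$$\sum_i\partial_iW_i=2h\sum_{i<k}\delta(x_i-x_k)-2\sum_i\sum_{j=1}^{K-1}\delta(x_i-b_j).$$

Expanding $\|A_i\Psi\|^2$ gives an exact identity for $H_0=H+e_n$:

$$hH_0=\frac12\int r^\dagger r\,dx-\sum_{j=1}^{K-1}\big[u^\dagger(b_j)u(b_j)+m_j^2\big].\tag{S2}$$

We put $\mathsf H=hH_0/\epsilon^2$.

Fix a length $L\ge1$. Let $0\le\chi_j\le1$ be smooth, supported in $I_j$, and equal to 1 except within L of the finite endpoints. Its edges have an N-independent shape with $|\chi_j'|,|\chi_j''|\le C/L$. Let V be the union of the windows $|x-b_j|\le2L$, and put $m_V=h\,\#\{x_i\in V\}$.

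Let $\zeta_j(x)=\zeta((x-\xi_j)/d)$, where $0\le\zeta\le1$ is smooth, equals 1 near 0, and is supported in $[-\frac14,\frac14]$. With $\kappa_j=(x-\xi_j)\zeta_j$, define the operators

$$q_j=\frac h2\sum_i\kappa_j(x_i),\qquad\nu_j=\frac{h\sum_i\chi_j(x_i)-2}{2\epsilon},\qquad p_j=\frac{-ih}{2\epsilon}\sum_i\big(\chi_j(x_i)\partial_i+\tfrac12\chi_j'(x_i)\big),$$

$$D=h\sum_i\min\{d/2,|x_i-\xi_1|,\dots,|x_i-\xi_K|\}.$$

An n-boson vector is *confined* if $|n-N|\le R$ and it is supported where $D\le R$ and all $|\nu_j|\le R$. Here R is arbitrary but independent of N. A sequence of confined vectors is *regular* if

$$\|\Psi\|_*^2=\|\Psi\|^2+\epsilon^{-2}\|r\Psi\|^2$$

is bounded. Estimates hold for N large, depending on R and L. Constants C may depend on R, but only constants $C_L$ depend on L.

**Lemma 1.** *For confined Ψ,*

$$\int_V\big(\|u\Psi\|^2+\|u'\Psi\|^2\big)\le C_L\epsilon^2\|\Psi\|_*^2,\qquad\|m_V\Psi\|^2+\int_V\|u^2\Psi\|^2\le\frac{C_L\epsilon^2}d\|\Psi\|_*^2,\tag{S3}$$

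$$\|u(b_j)\Psi\|+\|m_j\Psi\|+\epsilon\|p_j\Psi\|\le C\epsilon\|\Psi\|_*,\tag{S4}$$

$$\tfrac17\|\Psi\|_*^2-C\|\Psi\|^2\le\langle\Psi,\mathsf H\Psi\rangle\le\|\Psi\|_*^2 .\tag{S5}$$

*The bounds (S3) also hold for windows of any other fixed size.*

*Proof.* On the support of Ψ, also after a particle is removed, we have $|q_j|\le C$, $m_V\le C/d$ and $|m_j|\le C\epsilon+m_V\le C/d$.

For $\xi_j<x<b_j$ we have $W(x)-1=m_j+\frac h2-h\,\#\{x\le x_i<b_j\}$. The bound on D then gives, for $\xi_j\le z\le x$,

$$\int_z^x|W-1|\le C+\frac{C(x-z)}d,\qquad|W(x)-1|\le\frac Cd+\frac C{x-\xi_j}.\tag{S6}$$

The mirror statements hold to the left of $\xi_j$.

Solve $u'+Wu=r$ on $I_j$ at fixed positions of the other particles:

$$u(x)\Psi=F(x)c+\varrho(x),\qquad F(x)=e^{-\int_{\xi_j}^xW},\qquad\varrho(x)=\int_{\xi_j}^xe^{-\int_z^xW}r(z)\Psi\,dz .\tag{S7}$$

Here $c=u(\xi_j)\Psi$, and $\|c\|\le C(\|\Psi\|+\|r\Psi\|)$ by Sobolev's inequality. By (S6), $F\le Ce^{-|x-\xi_j|/2}$ on $I_j$, and $F\le Ce^{-|x-\xi_j|}$ for $|x-\xi_j|\le d/2$. Young's inequality gives $\|\varrho\|_{H^1(I_j)}\le C\|r\Psi\|$. This proves the first bound in (S3).

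The second follows from $\int_Vu^\dagger u=m_V\le C/d$ and from Sobolev's inequality in the form

$$\|u(x)^2\Psi\|^2\le C\int_V\big(\|u(x)u(z)\Psi\|^2+\|u(x)u'(z)\Psi\|^2\big)dz\qquad(x\in V).$$

By (S6), $\int_{\xi_j}^{b_j}\exp(-2\int_z^{b_j}W)\,dz\to\frac12$ uniformly in the configuration. The Cauchy-Schwarz inequality gives

$$\|u(b_j)\Psi\|\le C\epsilon\|c\|+\big(2^{-1/2}+o(1)\big)\|r\Psi\|_{L^2(\xi_j,b_j)} .$$

The same holds with the interval $(b_j,\xi_{j+1})$. Squaring and averaging the two bounds,

$$\sum_j\|u(b_j)\Psi\|^2\le\tfrac13\|r\Psi\|^2+C\epsilon^2\|\Psi\|^2 .$$

By (S3), $\|m_j\Psi\|^2\le C\epsilon^2\|\Psi\|^2+o(\epsilon^2)\|\Psi\|_*^2$. Inserting both estimates in (S2) gives (S5).

Finally, write $\partial_i=A_i-W_i$ in $p_j$. The $A_i$ contribute at most $C\epsilon^{-1}\|r\Psi\|$. By (S1), the rest is a multiplication operator bounded by $C\epsilon^{-1}(|m_j|+|m_{j-1}|+m_V)$. ∎

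Let G be a smooth, real, compactly supported function of $(q,\nu,D)$. Then $\sum_i|\partial_iG|^2\le CNh^2/\epsilon^2\le C$. We have the localization identity

$$\langle G\Psi,H_0G\Psi\rangle={\rm Re}\langle G^2\Psi,H_0\Psi\rangle+\tfrac12\sum_i\|(\partial_iG)\Psi\|^2 .$$

Together with (S5) it gives, for *any* N-boson Ψ in the domain of H,

$$\|G\Psi\|_*^2\le C\|\Psi\|\big(\|\Psi\|+\|\mathsf H\Psi\|\big).\tag{S8}$$

The right-hand side is conserved in time. This is what lets us reach times of order $1/\epsilon$.

## Shape of the humps

Let $\Lambda=(xQ)'$. It satisfies $\int\Lambda Q=1$ and $\int\Lambda'Q=0$. Put $Q_j(x)=Q(x-\xi_j-q_j)$ and

$$a_j=\int\omega_j(z)u(z)\,dz,\qquad\omega_j(z)=\zeta_j(z)\Lambda(z-\xi_j-q_j).$$

We write ≃ for equality up to a vector whose norm tends to zero. For x-dependent vectors the norm is that of $L^2(dx)$.

**Lemma 2.** *For regular Ψ, the quantities*

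$$\int_{|x-\xi_j|<d/2}\big|W(x)-\tanh(x-\xi_j-q_j)\big|\,dx,\qquad D-\sum_j\int|x|\,Q(x-q_j)^2dx\tag{S9}$$

*tend to zero in probability with respect to $|\Psi|^2$. Moreover,*

$$u(x)\Psi\simeq\sum_jQ_j(x)\,a_j\Psi .\tag{S10}$$

*Proof.* Consider the random measure $\pi_j=h\sum_{x_i\in I_j}\delta_{x_i-\xi_j}$. Its mass tends to 2. By (S7),

$$\Big\langle\int_{|x|>\ell}\min(|x|,d)\,d\pi_j\Big\rangle\le C\big(e^{-\ell/2}+d\epsilon^2\big),\tag{S11}$$

so its laws are tight.

For real $v\in C_c^\infty$, put $v_i=v(x_i-\xi_j)$ and $Y=h\sum_i(2v_iW_i-v_i')$. The two-body part of Y is $2h^2\sum_{i<k}v(\max(x_i,x_k)-\xi_j)$. Hence Y is Lipschitz with $|\partial_iY|\le Ch$. Integration by parts gives

$$\|Y\Psi\|^2=2h\,{\rm Re}\sum_i\langle v_iY\Psi,A_i\Psi\rangle+h\sum_i\langle\Psi,v_i(\partial_iY)\Psi\rangle=O(\epsilon).$$

Let $S(x)=\pi_j(-\infty,x)-1+m_{j-1}$. The jumps of $S^2$ are $2hW_i$, so $Y=-\int v'\,(S^2dx+dS)$.

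Every limit law is therefore concentrated on solutions of $S'+S^2={\rm const}$ with $S(\pm\infty)=\pm1$. These are $S=\tanh(x-q)$. By (S11) the truncated first moments converge as well. This identifies q with the limit of $q_j$ and proves the claim about D.

The region $|x-\xi_j|>\ell$ contributes to the first quantity in (S9) at most the integral in (S11), plus $Ce^{-\ell}+d(|m_j|+|m_{j-1}|+h)$. The last term has mean $O(\epsilon d)$. This proves (S9).

Let $\mathcal B$ be the set of configurations where that first quantity exceeds a fixed positive number. Removing a particle changes the quantity by $O(hd)$, so $1_{\mathcal B}u(x)\Psi\simeq0$. Since $u(x)\Psi$ is bounded in $H^1(dx)$, Sobolev's inequality gives $1_{\mathcal B}c\simeq0$.

Thus in (S7) we may replace $F(x)c$ by $Q_j(x)\cosh(q_j)c$. The error has norm $o(1)e^{-|x-\xi_j|}$, uniformly for $|x-\xi_j|\le d/2$. Integration against $\omega_j$ shows that $a_j\Psi\simeq\cosh(q_j)c$. Hence

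$$F(x)c=Q_j(x)a_j\Psi+o(1)e^{-|x-\xi_j|}\qquad(|x-\xi_j|\le d/2),\tag{S12}$$

and (S10) follows. ∎

## Collective coordinates

Three kinds of operators preserve regularity, with asymptotic bounds independent of L.

*Smooth functions of $(q,\nu,D)$.* For such a function G we use $[A_i,G]=\partial_iG$.

*The unitaries $U(s)=e^{is\cdot p}$, $s\in\mathbb R^K$.* They move each particle by $O(h/\epsilon)$, rigidly outside V, and preserve cells and ordering. Therefore $\|rU\Psi\|\le\|r\Psi\|+C_Lh\|\Psi\|_*$ by (S3). They change q and D by $O(h/\epsilon)$, and ν by $O(1/d)$.

*The operators $a_j$ and $a_j^\dagger$.* Introduce the derivation $B^\sharp(x)=h^{-1}[r(x),B]$. The commutation relations give

$$\begin{aligned}a_j^\sharp(x)&=-\int_{z<x}\omega_j(z)u(z)u(x)\,dz+\int\omega_j(z)^\sharp(x)\,u(z)\,dz,\\(a_j^\dagger)^\sharp(x)&=\omega_j'(x)+W(x)\omega_j(x)+\int_{z<x}u^\dagger(z)u(x)\omega_j(z)\,dz+\int u^\dagger(z)\,\omega_j(z)^\sharp(x)\,dz .\end{aligned}\tag{S13}$$

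For a function G of $q_j$, with $\tilde q=q_j+\frac h2\kappa_j(x)$,

$$G^\sharp(x)=\tfrac12\kappa_j'(x)G'(\tilde q)\,u(x)+h^{-1}[G(\tilde q)-G(q_j)]\,r(x).\tag{S14}$$

The last term is $O(\epsilon d)$ on regular sequences. A field smeared with a configuration-dependent kernel has norm at most $\sqrt{hn}$ times the largest $L^2$ norm of the kernel. Both expressions in (S13) are therefore bounded on regular sequences. Since $rB=Br+hB^\sharp$, regularity is preserved.

We now pass to the limit. It suffices to prove the theorem along an arbitrary free ultrafilter, along which every bounded numerical sequence converges. Bounded sequences of vectors with bounded $n-N$, taken modulo ≃, span a Hilbert space. Let $\mathcal K$ be the closed span of the regular sequences, and let P be the projection onto it.

Consider also the operators $u_j[\omega]=\int\zeta_j(z)\omega(z-\xi_j;q_j)u(z)\,dz$, where $q\mapsto\omega(\cdot\,;q)$ is bounded and continuous with values in real $L^2$. These operators, their adjoints, the functions of $(q,\nu)$ and the $U(s)$ all commute in the limit on confined sequences.

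To see this, approximate ω uniformly for bounded q by finite sums of products of a function of q and a function of z. Then use $[u,u^\dagger]=h\delta$ and the smallness of the displacement caused by U. Adding a particle changes q by $O(hd)$ and ν by $O(h/\epsilon)$. The $p_j$ commute exactly, because the $\chi_j$ have disjoint supports.

By (S10), on $\mathcal K$,

$$u_j[\omega]=\Big(\int\omega(z;q_j)Q(z-q_j)\,dz\Big)a_j .\tag{S15}$$

The difference of the two sides commutes with its adjoint, so the adjoint identity holds too. Since $\int_{I_j}u^\dagger u\to2=\int Q^2$, (S10) also shows that $a_j$ is isometric on $\mathcal K$. Being normal, it is unitary there, and we write $a_j=e^{i\theta_j}$.

By (S4), $U(s)$ is strongly continuous on $\mathcal K$. For real s,

$$|\langle\Phi,(p_j-s^{-1}\sin sp_j)\Psi\rangle|\le|s|\,\|p_j\Phi\|\,\|p_j\Psi\|.\tag{S16}$$

Hence matrix elements of $p_j$ between regular sequences converge to those of the generator.

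The joint spectral theorem now assigns to every sequence Ψ a measure $\mu[\Psi]$ in the variables $(q,\theta,p,\nu)$, namely the spectral measure of $P\Psi$. Its mass is $\|P\Psi\|^2$, and it depends continuously on Ψ in total variation.

This measure does not depend on L. For two values of L, the operators $\nu_j$ and $p_j$ differ only in the windows. By (S3), the Cauchy-Schwarz inequality and $m_V\le C/d$, the differences are $O(d^{-1/2})$ on regular sequences. Inserting a cutoff in ν shows that $\mathcal K$ is the same, and Duhamel's formula shows that the $U(s)$ agree on it.

We will represent the phase by

$$\Theta_j=\tfrac32a_j-\tfrac12a_j^\dagger a_j^2 ,$$

which also equals $e^{i\theta_j}$ on $\mathcal K$. Near $b_j$, define $\eta_j$ by

$$\epsilon^{-1}u(b_j+x)=T_j(x)+\eta_j(x),\qquad T_j(x)=2\sqrt g\,\big(e^{q_j-x}\Theta_j+e^{x-q_{j+1}}\Theta_{j+1}\big).\tag{S17}$$

For regular Ψ and every fixed ℓ,

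$$\limsup\|\eta_j\Psi\|_{H^1(-\ell,\ell)}\le C\limsup\|\Psi\|_*,\tag{S18}$$

with C independent of both ℓ and L.

Indeed, for $x<0$, (S12) and (S6) show that $\epsilon^{-1}Fc$ converges locally in $H^1$ to the first term of $T_j\Psi$. The second term of $T_j\Psi$ is bounded in $H^1(-\infty,0)$, and $\epsilon^{-1}\varrho$ is bounded in $H^1(I_j)$. The side $x>0$ is symmetric.

## Forces between the humps

Let X be the vector field of the chain (4),

$$X=\sum_j\big(p_j\partial_{q_j}+\nu_j\partial_{\theta_j}+{\rm Re}f_j\,\partial_{p_j}-{\rm Im}f_j\,\partial_{\nu_j}\big).$$

**Lemma 3.** *Let Ψ be a sequence of N-boson vectors with $\|\Psi\|$ and $\|\mathsf H\Psi\|$ bounded. Put $\Psi_\tau=e^{-iH_0\tau/\epsilon}\Psi$ and $\mu_\tau=\mu[\Psi_\tau]$. Then, for every smooth compactly supported b,*

$$\mu_\tau(b)-\mu_0(b)=\int_0^\tau\mu_{\tau'}(Xb)\,d\tau' .\tag{S19}$$

*Proof.* Call B *elementary* if it is a product of smooth functions of $(q,\nu,D)$ and of operators $U(s)$, $\Theta_j$ and $\Theta_j^\dagger$. For regular Φ and Ξ, define the form

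$$\dot B(\Phi,\Xi)=\frac i\epsilon\big[H_0(\Phi,B\Xi)-H_0(B^\dagger\Phi,\Xi)\big].$$

It obeys the product rule $(B_1B_2)^{\displaystyle\cdot}(\Phi,\Xi)=\dot B_1(\Phi,B_2\Xi)+\dot B_2(B_1^\dagger\Phi,\Xi)$. We compute it for each kind of factor. The estimates hold for arbitrary regular sequences, so they will be uniform in τ.

*Step 1: phases.* Let $\mathcal I(y)=\int_{-\infty}^y\Lambda Q=\frac12(1+\tanh y+yQ^2)$. Differentiation gives

$$\Lambda'+\Lambda\tanh y=(1-2\mathcal I)Q .$$

The terms of (S13) containing $\omega_j^\sharp$ vanish in the limit, by (S14), (S15) and $\int\Lambda'Q=0$. For the other terms we use Lemma 2 and (S15). The latter applies uniformly in x, because the truncated kernels form a relatively compact family in $L^2$. With $\mathcal I$ evaluated at $x-\xi_j-q_j$, we obtain

$$a_j^\sharp\simeq-\mathcal I\,e^{i\theta_j}u,\qquad(a_j^\dagger)^\sharp\simeq(1-2\mathcal I)Q_j+\mathcal I\,e^{-i\theta_j}u .$$

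The product rule gives $\Theta_j^\sharp\simeq\frac12[a_j^\sharp-e^{2i\theta_j}(a_j^\dagger)^\sharp]$, and similarly for $\Theta_j^\dagger$. On $I_j$ we have $Q_j\simeq e^{-i\theta_j}u$, and $\mathcal I$ cancels. Thus

$$\Theta_j^\sharp\simeq-\beta\,u\,\Theta_j,\qquad(\Theta_j^\dagger)^\sharp\simeq\beta\,\Theta_j^\dagger u,$$

where β takes the value $\beta_k=0,\frac12,1$ on the cells $I_k$ with $k<j$, $k=j$, $k>j$, respectively.

The operator $\Theta_j$ commutes with $u^\dagger(b_k)u(b_k)$, and it lowers $m_k$ by h for $k\ge j$. Put $\Xi'=\Theta_j\Xi$. Since $r\Phi$ and $r\Xi$ are $O(\epsilon)$, (S2) gives

$$\frac\epsilon i\dot\Theta_j(\Phi,\Xi)=-\frac12\int\beta\big(\langle r\Phi,u\Xi'\rangle+\langle u\Phi,r\Xi'\rangle\big)dx+2\sum_{k=j}^{K-1}\langle\Phi,m_k\Xi'\rangle+o(\epsilon).$$

By (S1) and (S4), as a form on regular sequences,

$$\int_{I_k}(r^\dagger u+u^\dagger r)=\big[u^\dagger u\big]_{b_{k-1}}^{b_k}+2h\sum_{x_i\in I_k}W_i=2(m_k+m_{k-1})+O(\epsilon^2).$$

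The coefficients add up to

$$-\sum_k\beta_k(m_k+m_{k-1})+2\sum_{k=j}^{K-1}m_k=\tfrac12(m_j-m_{j-1})-m_K=\epsilon\nu_j+O(m_V+h).$$

With (S3) we conclude

$$\dot\Theta_j(\Phi,\Xi)=\langle\Phi,i\nu_j\Theta_j\Xi\rangle+o(1).\tag{S20}$$

*Step 2: positions and amplitudes.* For a real multiplier G,

$$\dot G(\Phi,\Xi)=\frac i{2\epsilon}\sum_i\big[\langle A_i\Phi,(\partial_iG)\Xi\rangle-\langle(\partial_iG)\Phi,A_i\Xi\rangle\big].$$

The $W_i$ cancel here, so $A_i$ may be exchanged for $\partial_i$. Expand $\partial_iG$ by the chain rule. By (S7), replacing $\kappa_j'$ by $\chi_j$ costs $o(1)$. With subscripts denoting partial derivatives,

$$\begin{aligned}\dot G(\Phi,\Xi)={}&\frac12\sum_j\langle\Phi,(p_jG_{q_j}+G_{q_j}p_j)\Xi\rangle+O\big(\|G_D\Phi\|+\|G_D\Xi\|\big)+o(1)\\&+\frac i{4\epsilon^2}\sum_j\int\chi_j'\big[\langle u'\Phi,uG_{\nu_j}\Xi\rangle-\langle uG_{\nu_j}\Phi,u'\Xi\rangle\big]dx .\end{aligned}\tag{S21}$$

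*Step 3: momenta.* The family $U(\lambda s)$ is the flow of the vector field $v=\frac h{2\epsilon}\sum_js_j\chi_j$. Differentiating the form H along this flow gives $h^{-1}\int v'\Sigma$, with the stress

$$\Sigma=u'^\dagger u'-\tfrac14(u^\dagger u)''-\tfrac12u^{\dagger2}u^2 .$$

Integration over λ yields

$$\dot U(\Phi,\Xi)=\frac i{2\epsilon^2}\sum_js_j\int_0^1d\lambda\int\chi_j'\,\big\langle U((\lambda-1)s)\Phi,\Sigma\,U(\lambda s)\Xi\big\rangle dx .\tag{S22}$$

One derivative in $(u^\dagger u)''$ is moved onto $\chi_j'$. The quartic term contributes $o(1)$ by (S3).

Steps 1–3 and Lemma 1 show that, for elementary B and confined vectors,

$$|\dot B(\Phi,\Xi)|\le C_L\|\Phi\|_*\|\Xi\|_* .\tag{S23}$$

*Step 4: fluxes.* Insert (S17) into (S21) and (S22). On $\mathcal K$, the terms quadratic in $T_j$ do not depend on x:

$${\rm Im}(\bar T_jT_j')=8g\,{\rm Im}E_j,\qquad|T_j'|^2-\tfrac14(|T_j|^2)''=-8g\,{\rm Re}E_j .$$

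The integral of $\chi_j'$ is $+1$ near $b_{j-1}$ and $-1$ near $b_j$. These terms therefore give $-\sum_j{\rm Im}f_j\,G_{\nu_j}$ in (S21), and $i\sum_js_j\,{\rm Re}f_j\,U(s)$ in (S22). They are exactly the force terms of X.

The terms quadratic in η are $O(1/L)$ in the limit, by (S18). After an integration by parts, each mixed term contains one factor $\eta_j[v]=\int v\eta_j\,dx$, or its adjoint, with a fixed $v\in C_c^\infty$.

*Step 5: the mixed terms average to zero.* Let $B_1$ and $B_2$ be elementary, each with a compactly supported multiplier as its rightmost factor. By (S8), $B_1\Psi_\tau$ and $B_2\Psi_\tau$ are regular, uniformly in τ. We claim that

$$\int_0^\tau\langle B_1\Psi_{\tau'},\eta_j[v]B_2\Psi_{\tau'}\rangle\,d\tau'\to0 .\tag{S24}$$

The functions $\varphi''-\varphi$ with $\varphi\in C_c^\infty$ are dense in $L^2$. By (S18) it suffices to treat $v=\varphi''-\varphi$. For such v we have $\int vT_j=0$.

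Put $O_\varphi=\int\varphi(x)u(b_j+x)\,dx$. Since $e_{n-1}-e_n=-\frac12+O(h)$,

$$[H_0,u]=\tfrac12(u''-u)+u^\dagger u^2+O(h)u .$$

Together with (S3), this gives $\dot O_\varphi=\frac i2\eta_j[v]+o(1)$.

On confined vectors, $O_\varphi$ and $O_\varphi^\dagger$ have norm $O(d^{-1/2})$, because a window holds a mass $O(1/d)$. Their commutators with r are $O(h)$. They therefore map regular sequences to confined ones with $\|\cdot\|_*\to0$. By the product rule and (S23),

$$\frac d{d\tau}\langle B_1\Psi_\tau,O_\varphi B_2\Psi_\tau\rangle=\frac i2\langle B_1\Psi_\tau,\eta_j[v]B_2\Psi_\tau\rangle+o(1).$$

Here we used that $H_0$ is local in configuration space. This lets us replace $\Psi_\tau$ by the regular sequence $G_1\Psi_\tau$, where the cutoff $G_1$ equals 1 near the supports of the outermost multipliers. The quantity being differentiated tends to zero, so (S24) follows.

*Step 6: conclusion.* Take $b=b_0(q,\nu)e^{is\cdot p+il\cdot\theta}$ with real $b_0\in C_c^\infty$ and $l\in\mathbb Z^K$. Represent it by $B=\tilde G\,U(s)\,\Theta^l\,G$, where negative powers mean adjoints.

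Here G is $b_0$ times a cutoff in D. By (S9) that cutoff can be chosen so wide that $G=b_0$ and $G_D=0$ on $\mathcal K$. The factor $\tilde G$ is built in the same way from a function equal to 1 on the support of $b_0$. By (S8), $G\Psi_\tau=GP\Psi_\tau$ in the limit, and likewise for $\tilde G$. Hence $\mu_\tau(b)=\lim\langle\Psi_\tau,B\Psi_\tau\rangle$.

Now integrate

$$\frac d{d\tau}\langle\Psi_\tau,B\Psi_\tau\rangle=\dot B(G_1\Psi_\tau,G_1\Psi_\tau).$$

By Steps 1–4, the main terms converge to $\mu_\tau(Xb)$. The convergence is uniform on bounded time intervals. Indeed, (S16) approximates these terms uniformly by expectations of elementary operators, which are equi-Lipschitz in τ by (S23). The mixed terms drop out by (S24).

Thus (S19) holds up to $O(1/L)$. Neither side depends on L, so it holds exactly. Fourier expansion in p and θ extends it to all test functions, since (S4) bounds the second moment of p on compact sets of $(q,\nu)$. ∎

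## Proof of the convergence of the density matrices

*The initial state.* Let $\Psi=\phi^{\otimes N}$. Denote by $\overline W$ and ${\rm Var}\,W$ the mean and variance of $W(x)$ in $\phi^{\otimes(N-1)}$. Then

$$\|r\Psi\|^2=2K\int\big(|\phi'+\overline W\phi|^2+|\phi|^2\,{\rm Var}\,W\big)dx .$$

In $H^1(I_j)$ we have $\sqrt{2K}\phi=e^{i\theta_j^0}Q(x-X_j)+O(\epsilon)$. Hence $\overline W=\tanh(x-X_j)+O(\epsilon)$ uniformly on $I_j$. Also ${\rm Var}\,W\le Nh^2$. It follows that $\|r\Psi\|=O(\epsilon)$.

The means of D and $\nu_j^2$ are bounded. Wide cutoffs in $(D,\nu)$ therefore approximate Ψ by regular sequences, and $\Psi\in\mathcal K$.

The law of large numbers gives $q=q^0$. From $u(x)\Psi=\sqrt{2K}\phi(x)\phi^{\otimes(N-1)}$ we get $\theta=\theta^0$, up to a common phase that drops out of (6).

To find the law of p and ν, put $\alpha=h/2\epsilon$ and define the one-body operators

$$\hat p=-i\sum_js_j\big(\chi_j\partial+\tfrac12\chi_j'\big),\qquad\hat n=\sum_js_j'\big(\chi_j-\tfrac1K\big).$$

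The characteristic function is $\langle\phi,e^{i\alpha\hat p}e^{i\alpha\hat n}\phi\rangle^N$. We have $N\alpha^2\to K\sigma^2/2$ and $N\alpha^3\to0$.

The overlaps between humps are $O(de^{-d})=o(\epsilon)$, so $N\alpha\langle\hat p+\hat n\rangle\to s\cdot p^0+s'\cdot\nu^0$. Using $\int Q'^2=\frac23$,

$$\langle\hat p^2\rangle\to\frac{|s|^2}{3K},\qquad\langle\hat n^2\rangle\to\frac{|s'|^2}K-\frac{(\sum_js_j')^2}{K^2},\qquad\langle\hat p\hat n\rangle\to0 .$$

Expansion to second order in α gives the Gaussian law (5).

*Removing the energy bound.* Let Ξ be a regular N-boson sequence, and let $G_1$ be a cutoff equal to 1 near its support. For a unit vector Φ and $\lambda\ge1$, put $\Phi_\lambda=(\mathsf H-i\lambda)^{-1}\Phi$. By (S8), $\|G_1\Phi_\lambda\|_*\le C\lambda^{-1/2}$. Locality and (S5) give

$$|\langle\Phi,\mathsf H(\mathsf H+i\lambda)^{-1}\Xi\rangle|=|\mathsf H(G_1\Phi_\lambda,\Xi)|\le C\lambda^{-1/2}.$$

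Thus $i\lambda(\mathsf H+i\lambda)^{-1}\Xi$ lies within $C\lambda^{-1/2}$ of Ξ, and it satisfies the hypothesis of Lemma 3. Consequently $\phi^{\otimes N}$ is a norm limit of sequences that satisfy it.

*Solving the Liouville equation.* Let $\mathcal F_\tau$ be the flow of X. Let $\mathcal O_\tau$ be the open set of data whose trajectory exists on $[0,\tau]$.

For $b\in C_c^\infty(\mathcal O_\tau)$, the functions $b\circ\mathcal F_{-\tau'}$ with $0\le\tau'\le\tau$ are smooth and supported in a common compact set. Using them as a time-dependent test function in (S19) gives $\mu_\tau(b\circ\mathcal F_{-\tau})=\mu_0(b)$. Therefore

$$\mu_\tau\ge(\mathcal F_\tau)_*\big(\mu_0|_{\mathcal O_\tau}\big).\tag{S25}$$

By unitarity this inequality survives norm approximation of the initial vector, so it holds for $\phi^{\otimes N}$.

Under the hypotheses of the theorem $\mu_0(\mathcal O_\tau)=1$; for $\sigma>0$ this is shown in the next section. Since $\mu_\tau$ has mass at most 1, equality holds in (S25), and $\Psi_\tau\in\mathcal K$.

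*Density matrices.* By boundedness, (S10) extends to all of $\mathcal K$. On bounded ranges of $q_j$, approximate $Q_j(x)$ by finite sums of products and iterate (S10). This gives

$$u(x_1)\cdots u(x_k)\Psi_\tau\simeq\prod_{l=1}^k\Big(\sum_jQ_j(x_l)a_j\Big)\Psi_\tau\quad\text{in }L^2(dx_1\cdots dx_k).$$

The Gram kernel of the left side is $((2K)^k+o(1))\rho^{(k)}$. That of the right side is asymptotically $(2K)^k\,\mathbb E|\phi_\tau\rangle\langle\phi_\tau|^{\otimes k}$. The $L^2$ distance of the vectors controls the trace distance of their Gram kernels. This proves (6) at fixed τ.

By (S23) and the norm approximation above, any sequence $\tau_N\to\tau$ gives the same measure $\mu_\tau$. The convergence is therefore uniform on $[0,\tau_0]$. ∎

## Collisions, break-up and lifetime

For $g=0$ the chain is free and its solutions are global. For $g>0$ we use Moser's solution [S4], whose complex version was studied in Ref. [S5].

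Let J be the tridiagonal matrix with $J_{jj}=w_j\equiv\dot z_j(0)$, $J_{j,j+1}=1$ and $J_{j+1,j}=-4gE_j(0)$. Let $\Delta_k(\tau)$ be the leading $k\times k$ minor of $e^{-\tau J}$, with $\Delta_0=1$.

The first k powers of J, starting from the zeroth and applied to the first basis vector, give a triangular basis of the first k coordinates. The same is true of $J^T$. Hence

$$\det\big(\partial_\tau^{a+b}\Delta_1\big)_{0\le a,b<k}=\Delta_k\prod_{j<k}J_{j+1,j}^{\,k-j}.\tag{S26}$$

Sylvester's determinant identity then gives $\partial_\tau^2\ln\Delta_k=J_{k+1,k}\Delta_{k-1}\Delta_{k+1}/\Delta_k^2$ for $k<K$, while $\ln\Delta_K$ is linear in τ. Therefore

$$z_k(\tau)=z_k(0)-\ln\frac{\Delta_k(\tau)}{\Delta_{k-1}(\tau)}$$

solves (4) as long as no $\Delta_k$ vanishes.

Now let $\sigma>0$. Adding a common constant to all $w_j$ changes neither the zeros of the $\Delta_k$ nor the eigenvalue differences of J. Modulo such constants the law of w has a density. It is thus enough to show that the exceptional sets below have Lebesgue measure zero in $\mathbb C^K$.

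*No collisions.* Fix $\tau>0$. The entire function $w\mapsto\Delta_k$ is not identically zero. Indeed, set $w_1=\dots=w_k=0$ and send the other $w_j$ to $+\infty$. Then $\Delta_k$ tends to the determinant of the exponential of a traceless matrix, which is 1.

Every τ-slice of the real-analytic set $\{(\tau,w):\tau>0,\ \Delta_k=0\}$ therefore has real dimension at most $2K-2$. The set has dimension at most $2K-1$, and its projection to $\mathbb C^K$ has measure zero. This proves almost sure global existence and completes the proof of the theorem.

*Break-up.* Outside a proper algebraic set, the eigenvalues $\lambda_j$ of J are simple and locally holomorphic in w. Suppose ${\rm Re}(\lambda_j-\lambda_l)$ vanished on a set of positive measure. Then $\lambda_j-\lambda_l$ would locally equal a constant $c_0$, and the polynomial $\prod_{j\ne l}(\lambda_j-\lambda_l-c_0)$ in w would vanish identically. This is false for widely spaced $w_j$. So almost surely ${\rm Re}\lambda_1<\dots<{\rm Re}\lambda_K$.

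Write $\Delta_1=\sum_jc_je^{-\tau\lambda_j}$. By (S26) and the Cauchy-Binet formula, $\Delta_k$ is a nonzero multiple of

$$\sum_{|S|=k}\ \prod_{j\in S}c_je^{-\tau\lambda_j}\prod_{j<l\in S}(\lambda_j-\lambda_l)^2 .$$

Since $\Delta_K\ne0$, no $c_j$ vanishes. The term $S=\{1,\dots,k\}$ dominates for large τ. This proves (8), with $v_j={\rm Re}\lambda_j$.

*Occupations.* Let $\sigma>0$ and $g\ge0$. Different humps become orthogonal as $d\to\infty$. By (6), the occupation fractions converge to the eigenvalues of $\Gamma_\tau=\mathbb E|\psi_\tau\rangle\langle\psi_\tau|$ on $L^2(\mathbb R;\mathbb C^K)$, where $\psi_\tau$ has components $(2K)^{-1/2}e^{i\theta_j}Q(\cdot-q_j)$.

The mean velocity $K^{-1}\sum_jp_j$ is Gaussian with variance $\sigma^2/6K$ and is independent of the relative data. Its only effect is to translate $\psi_\tau$. The translates of a nonzero $L^2$ function span an infinite-dimensional space, so $\Gamma_\tau$ has infinite rank for $\tau>0$.

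The translation has a probability density bounded by $\sqrt{3K/\pi}/(\sigma\tau)$. For a unit vector φ, Young's inequality with $\int Q=\pi$ gives

$$\int|\langle\varphi,\psi_\tau(\cdot-y)\rangle|^2dy\le\frac{\pi^2}2 .$$

The product of these two bounds is (9).

Finally, $\Gamma_\tau$ is continuous in τ, and $\Gamma_0$ is a rank-one projection. With (9) and the uniformity in (6), this places the first time at which $n_1=1-1/e$ between two positive multiples of $1/\epsilon$. Since $1/\epsilon\sim\sigma\sqrt{N/2K}$, the lifetime is of exact order $\sqrt N$. ∎

**References**

[S1] J. B. McGuire, J. Math. Phys. **5**, 622 (1964).
[S2] Y. Martel, F. Merle, and T.-P. Tsai, Duke Math. J. **133**, 405 (2006); J. Jendrej, M. Kowalczyk, and A. Lawrie, Duke Math. J. **171**, 3643 (2022).
[S3] Z. Ammari and F. Nier, Ann. Sc. Norm. Super. Pisa Cl. Sci. **14**, 155 (2015).
[S4] J. Moser, Lecture Notes in Physics **38**, 467 (1975).
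[S5] V. S. Gerdjikov, E. G. Evstatiev, and R. I. Ivanov, J. Phys. A **31**, 8221 (1998).
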